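\documentclass{amsart}

\usepackage{amssymb,mathtools,esint}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\BB{\mathbb{B}}
\newcommand\EE{\mathbb{E}}
\newcommand\NT{\mathcal{N}}
\newcommand\TT{\mathcal{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\1{\mathbf{1}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[The polyharmonic Dirichlet problem]{The $L^p$ Dirichlet problem for polyharmonic equations of high order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic size, as $m\to\infty$, of the range of $p$ for which the $L^p$ Dirichlet problem for $\Delta^m$ is well posed in every bounded Lipschitz domain in $\R^{n+1}$. Shen's range $0\le \frac12-\frac1p\le\frac1n$ was known to be optimal for $n\le 2m$. We show that it is optimal to within a factor $1+\varepsilon$ for all $n$ up to $m^2/(\log m)^{A(\varepsilon)}$. Near $n=m^2$ the range stops shrinking: the problem is well posed in every dimension if $0\le\frac12-\frac1p\le 2^{-15}m^{-2}$, and this is optimal to within a power of $\log m$. In particular, the best exponent valid in all dimensions is $2+m^{-2+o(1)}$, and not the exponent $2m/(m-1)$ suggested by the classical counterexamples.
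\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $m\ge2$ and $n\ge3$, and let $\Omega\subset\R^{n+1}$ be a bounded Lipschitz domain. This paper concerns the Dirichlet problem
\begin{equation}\label{eqn:D}
\left\{\begin{gathered}
\Delta^m u=0\text{ in }\Omega,\qquad
\partial^\alpha u=f_\alpha\text{ on }\partial\Omega\text{ for }|\alpha|\le m-1,\\
\|\NT(\nabla^{m-1}u)\|_{L^p(\partial\Omega)}\le C\sum_{|\alpha|\le m-1}\|f_\alpha\|_{L^p(\partial\Omega)},
\end{gathered}\right.
\end{equation}
where $\NT$ is the nontangential maximal operator. We call this problem $(D)_p$. It is always well posed for $p=2$, and the exponents $p\ge2$ for which it is well posed form an interval. We measure the part of this interval common to all domains by
\begin{equation*}
\vartheta(m,n)=\sup\Bigl\{\frac12-\frac1p: p\ge 2,\ (D)_p\text{ is well posed in every such }\Omega\subset\R^{n+1}\Bigr\}.
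\end{equation*}
It is known that
\begin{equation}\label{eqn:known}
\frac1n\le\vartheta(m,n)\le\frac1{\min(n,2m)}.
\end{equation}
The lower bound is due to Shen \cite{She06A,She06B}. The upper bound was pointed out by Pipher and Verchota \cite{PipV95A,PipV95B}; see \cite[Section~1]{She06B}. The two bounds agree if $n\le 2m$. In the few other cases in which $\vartheta(m,n)$ has been computed, it equals $1/(2m)$, which corresponds to $p=2m/(m-1)$.

Our main result is that, for large $m$, it is the lower bound in \eqref{eqn:known} that is asymptotically correct until $n$ is nearly~$m^2$, and that neither bound is correct in much higher dimensions.

\begin{thm}\label{thm:main}
For all $m\ge2$ and $n\ge3$,
\begin{equation}\label{eqn:main:lower}
\vartheta(m,n)\ge\max\Bigl(\frac1n,\frac{2^{-15}}{m^2}\Bigr).
\end{equation}
For every $\varepsilon>0$ there are numbers $A$ and $m_0$ such that, for all $m\ge m_0$ and $n\ge3$,
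\begin{equation}\label{eqn:main:upper}
\vartheta(m,n)\le(1+\varepsilon)\max\Bigl(\frac1n,\frac{(\log m)^A}{m^2}\Bigr).
\end{equation}
\end{thm}

Thus $n\,\vartheta(m,n)\to1$ as $m\to\infty$, uniformly for $3\le n\le m^{2-\delta}$, for any $\delta>0$. For example, if $n=10m$ then the critical exponent is $2+(\frac25+o(1))/m$. Moreover, $\inf_n\vartheta(m,n)=m^{-2+o(1)}$.

The theorem is asymptotic in $m$. We do not compute $m_0$, we do not know whether the logarithm is needed, and we do not determine the range for the bilaplacian in dimensions $n+1\ge8$.

\subsection{Counterexamples and estimates in arbitrary domains}

Theorem~\ref{thm:main} rests on two results. The first supplies the counterexamples.

\begin{thm}\label{thm:example}
For every $\varepsilon>0$ there are $A$ and $m_0$ with the following property. Suppose that $m\ge m_0$ and $2m(1+\varepsilon)\le n\le\lceil m^2/(\log m)^A\rceil$. Then there are a bounded Lipschitz domain $\Omega\subset\R^{n+1}$ and a function $f\in C_0^\infty(\Omega)$ such that the solution $u\in W^{m,2}_0(\Omega)$ to $(-\Delta)^mu=f$ satisfies
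\begin{equation*}
\NT(\nabla^{m-1}u)\notin L^p(\partial\Omega)\quad\text{whenever}\quad\frac12-\frac1p\ge\frac{1+\varepsilon}n.
\end{equation*}
\end{thm}

The second limits the concentration of the energy of a solution. It needs no regularity of the boundary, and its exponents do not depend on the dimension. The terminology is explained in Section~\ref{sec:dfn}.

\begin{thm}\label{thm:energy}
Let $m\ge2$, $n\ge2^{14}m^2$ and $\theta=2^{-11}/m$. Let $u\in W^{m,2}(\BB_4)$ be a solution in $\BB_4\subset\R^{n+1}$ with an arbitrary closed obstacle. If $0<r\le1$, then
\begin{equation*}
\biggl(\int_{\BB_2}\biggl(\fint_{\BB(X,r)}|\nabla^mu|^2\biggr)^{1/(1-\theta)}dX\biggr)^{1-\theta}\le C(m,n)\,r^{-4m-1}\|u\|_{W^{m,2}(\BB_4)}^2.
\end{equation*}
\end{thm}

\subsection{The range of \texorpdfstring{$p$}{p} in the Dirichlet problem}

For the Laplacian, Dahlberg \cite{Dah79} proved well posedness for $2-\varepsilon<p\le\infty$. For $p$ near $2$, the problem \eqref{eqn:D} was solved by Dahlberg, Kenig and Verchota \cite{DahKV86} if $m=2$ and by Verchota \cite{Ver90} for all $m$. Pipher and Verchota treated general real constant coefficient operators \cite{PipV95A}. They also showed that for $\Delta^m$ every $p\ge2$ is allowed in three dimensions, and that this is false in higher dimensions \cite{PipV95B}.

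Shen's lower bound in \eqref{eqn:known} comes from a real variable argument that uses little about the operator beyond the $L^2$ theory. Barton \cite{Bar19} adapted that argument to obtain the same range for the $\dot W^{-1,p}$ Neumann problem for operators with rough self-adjoint $t$-independent coefficients. Barton's paper, which also reviews what is known about sharpness, was the starting point for this one.

One would expect the special structure of $\Delta^m$ to give a better range. Using Maz'ya's weighted positivity inequalities (see \cite{Maz02}), Shen proved in \cite{She06B} that $\vartheta(m,n)=1/(2m)$ if $n=2m+1$, or if $m=2$ and $n=6$. In \cite{She06C} he improved the lower bound for $m=2$ in all higher dimensions. The determination of $\vartheta(m,n)$ for $m\ge3$ and $n\ge2m+2$ is stated as an open problem in \cite[Section~1]{She06B}; see also \cite{BarM16,Gen25}. Theorem~\ref{thm:main} shows that, for large $m$, the special structure gains almost nothing until $n$ is close to $m^2$.

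\subsection{The method of proof}

A function $u$ is a solution with zero Dirichlet data on a set $F$ if it minimizes energy among the functions vanishing on $F$. Suppose that $F$ is a fine enough subset of the zero set of a given function, lying near a plane of moderate codimension. Then the normal derivatives on that plane of any competitor must be proportional to those of the given function. In this way we arrange that a single unknown function $h$ is charged the sum of the energies of $hU$, where $U$ runs over a family of our choice.

We choose modulated Riesz products. Because the order is high, a small shift in frequency changes the energy by a large factor. As a result, $h$ must have almost the same integral against each of the partial products, and a definite part of the energy reaches a Cantor set of small dimension. This is where the condition that $n$ be smaller than $m^2$ enters. We then repeat the configuration at all scales to build a Lipschitz graph.

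Riesz products are classical; see \cite[Chapter~V]{Zyg59}. Iterating one favorable block to produce a counterexample in potential theory is the method of Wolff \cite{Wol95}. Rescaled copies of a compact obstacle were used recently by Li \cite{Li26} to construct unbounded polyharmonic functions, and Lipschitz graphs over Cantor sets were used by Ma and Yang \cite{MaY26} for the fractional Laplacian. The search for a high dimensional obstruction was prompted by the theorem of Nemirovski\u\i\ and Semenov \cite{NemS73} on the failure of smooth approximation in Hilbert space, although we do not use that theorem.

Theorem~\ref{thm:energy} is proved by Maz'ya's method of weighted positivity \cite{Maz02,MayM14}. In place of a power of $|X|$ we use a nonlinear weight, resembling the potentials of Hedberg and Wolff \cite{HedW83}, built from the heat extension of the logarithm of a Newtonian potential.

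\subsection{Outline}

Section~\ref{sec:dfn} fixes notation and Section~\ref{sec:known} collects known results. In Section~\ref{sec:block} we construct the basic obstacle in $\R^n$. In Section~\ref{sec:Lipschitz} we prove Theorem~\ref{thm:example} and the bound~\eqref{eqn:main:upper}. Section~\ref{sec:positive}, which is independent of the preceding two sections, contains the proofs of Theorem~\ref{thm:energy} and of the bound~\eqref{eqn:main:lower}.

\section{Definitions}\label{sec:dfn}

We write $B(x,r)$ for balls in $\R^n$ and $\BB(X,r)$ for balls in $\R^{n+1}$, and set $\BB_r=\BB(0,r)$. Points of $\R^{n+1}$ are written $X=(x,t)$. We let
\begin{equation*}
\|u\|_r=\biggl(\fint_{\BB_r}|u|^2\biggr)^{1/2}.
\end{equation*}
Apart from some trigonometric polynomials, all functions are real valued. A function is \emph{polyharmonic} if $\Delta^mu=0$.

\subsection{Function spaces}

We let $\nabla^ju$ be the full tensor of derivatives of order $j$, with its Euclidean norm, so that $\int\nabla^mu\cdot\nabla^m\psi=\langle(-\Delta)^mu,\psi\rangle$ for test functions~$\psi$. If $d>2m$, then $\dot W^{m,2}(\R^d)$ is the completion of $C_0^\infty(\R^d)$ in the norm
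\begin{equation*}
\|f\|=\|\nabla^mf\|_{L^2(\R^d)}.
\end{equation*}
It is a space of functions by Hardy's inequality $\||x|^{-j}f\|_{L^2}\le C\|\nabla^jf\|_{L^2}$, valid for $2j<d$. We let $G(x)=c_{m,d}|x|^{2m-d}$ be the fundamental solution for $(-\Delta)^m$. The dimension $d$ will be clear from context.

\subsection{Obstacles}

Let $V\subset\R^d$ be open and let $F$ be closed. A function $u\in W^{m,2}_{loc}(V)$ \emph{vanishes on $F$} if $\chi u\in W_0^{m,2}(V\setminus F)$ for all $\chi\in C_0^\infty(V)$. If in addition $u$ is polyharmonic in $V\setminus F$, we call $u$ a \emph{solution in $V$ with obstacle~$F$}.

Let $d>2m$, let $F$ be compact, and let $\psi$ be of class $C^m$ in an open set containing~$F$. We let
\begin{equation*}
\TT_F\psi=\psi+g,
\end{equation*}
where $g$ is the element of $\dot W^{m,2}(\R^d)$ of least norm such that $\psi+g$ vanishes on $F$. Among the functions satisfying this constraint, $g$ is the only one that is polyharmonic outside $F$. In particular, $\TT_F$ is linear. We write $w_F=\TT_F1$. By orthogonality, if $f-1\in\dot W^{m,2}(\R^d)$ and $f$ vanishes on $F$, then
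\begin{equation}\label{eqn:Pythagoras}
\|f-1\|^2=\|w_F-1\|^2+\|f-w_F\|^2.
\end{equation}

\subsection{The Dirichlet problem}

If $Q\in\partial\Omega$, we let
\begin{equation*}
\NT H(Q)=\sup\{|H(X)|:X\in\Omega,\ |X-Q|<2\dist(X,\partial\Omega)\}.
\end{equation*}
Enlarging the aperture gives an equivalent $L^p$ norm. The data in \eqref{eqn:D} range over the closure in $L^p(\partial\Omega)$ of the arrays $(\partial^\alpha\psi|_{\partial\Omega})_{|\alpha|\le m-1}$, $\psi\in C_0^\infty(\R^{n+1})$, and are attained nontangentially. The problem is \emph{well posed} if for all such data there is exactly one solution with $\NT(\nabla^{m-1}u)\in L^p(\partial\Omega)$, and the estimate in \eqref{eqn:D} holds. The \emph{variational solution} with data $\psi\in W^{m,2}(\Omega)$ is the polyharmonic function in $\psi+W_0^{m,2}(\Omega)$.

\subsection{Constants}\label{sec:constants}

In Sections~\ref{sec:block} and~\ref{sec:Lipschitz} we always have $n\le m^2$. There we call a quantity \emph{admissible} if it is at most $\exp(m^{C_0})$ for some absolute constant $C_0$, and $C$, $C_1$, $C_2,\dots$ denote admissible constants. Products of admissible quantities, and their powers with exponent at most $m^3$, are admissible.

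This is a very weak requirement. In dimensions at most $m^2+1$, and for derivatives of order at most $4m$, it is met by the volume of the unit ball and its reciprocal, by $c_{m,d}^{\pm1}$, and by the derivatives of standard cutoff functions. It is also met by the constants given by the usual direct proofs of the Leibniz, Hardy, Sobolev, Poincar\'e and Caccioppoli inequalities and of the interior estimates for polyharmonic functions. Compactness arguments will be used only to choose the obstacle in Lemma~\ref{lem:obstacle} and the Lipschitz constant in Lemma~\ref{lem:graph}. Neither choice affects any constant~$C$.

\section{Regularity of solutions to the polyharmonic equation}\label{sec:known}

We begin with the Caccioppoli inequality. It is proved by testing the equation with $\chi^{2m}u$, for a cutoff function $\chi$, and interpolating the intermediate derivatives. The constant does not depend on the obstacle.

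\begin{lem}\label{lem:Caccioppoli}
If $u$ is a solution in $\BB_{2r}$ with any obstacle, then $\|\nabla^ju\|_r\le Cr^{-j}\|u\|_{2r}$ for $0\le j\le m$.
\end{lem}

Next we recall the spectral synthesis theorem of Hedberg and Wolff; see \cite{HedW83} and \cite[Theorem~9.1.3]{AdaH96}. Here $C_{j,2}$ is Bessel capacity.

\begin{thm}\label{thm:synthesis}
A function $u\in W^{m,2}_{loc}(V)$ vanishes on the closed set $F$ if and only if, for each $|\alpha|\le m-1$, the quasicontinuous representative of $\partial^\alpha u$ is zero on $F\cap V$ outside a set of $C_{m-|\alpha|,2}$ capacity zero.
\end{thm}

We will use the following facts about the problem \eqref{eqn:D}. Part (a) follows from the $L^2$ Dirichlet and regularity estimates of \cite{Ver90,PipV95A}. Part (b) is \cite[Theorem~1.9]{She06B}.

\begin{thm}\label{thm:Shen}
Let $\Omega\subset\R^{n+1}$ be a bounded Lipschitz domain.
\begin{enumerate}
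\item[(a)] The problem $(D)_2$ is well posed. For data coming from a function $\psi\in C_0^\infty(\R^{n+1})$, its solution is the variational solution.
\item[(b)] Let $p>2$. Then $(D)_p$ is well posed if and only if there are $C$ and $r_0>0$ such that
\begin{equation}\label{eqn:RH}
\biggl(\fint_{\partial\Omega\cap\BB(Q,r)}\NT(\nabla^{m-1}v)^p\biggr)^{1/p}\le C\biggl(\fint_{\partial\Omega\cap\BB(Q,2r)}\NT(\nabla^{m-1}v)^2\biggr)^{1/2}
\end{equation}
whenever $Q\in\partial\Omega$, $0<r<r_0$, and $v$ solves $(D)_2$ with data equal to zero on $\partial\Omega\cap\BB(Q,3r)$.
\end{enumerate}
\end{thm}

In particular, if $p>2$ and $(D)_p$ is well posed, then so is $(D)_q$ for $2\le q\le p$, and the estimate in \eqref{eqn:D} holds for variational solutions with smooth data.

\begin{rmk}\label{rmk:local}
If $v$ is as in part (b), then its extension by zero is a solution in $\BB(Q,2r)$ with obstacle $\R^{n+1}\setminus\Omega$. To see this, let smooth functions $\psi_k$ approximate the data of $v$, and let $\chi\in C_0^\infty(\BB(Q,3r))$ equal $1$ on $\BB(Q,2r)$. The functions $(1-\chi)\psi_k$ approximate the same data. The corresponding variational solutions have the asserted property, and by part (a) they converge to $v$ in $L^2(\Omega)$. By Lemma~\ref{lem:Caccioppoli} they converge in $W^{m,2}_{loc}(\BB(Q,2r))$.
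\end{rmk}

\section{Concentration of energy on a Cantor set}\label{sec:block}

In this section and the next, $0<\gamma<1/2$ is fixed and $m$ is large, depending only on $\gamma$. We set
\begin{equation*}
L=\lceil\log m\,\log\log m\rceil,\qquad J=\lceil e^L\rceil,\qquad b=50L,\qquad\Lambda=\lceil(32b)^{1/\gamma}\rceil,
\end{equation*}
and assume that
\begin{equation}\label{eqn:hyp}
(1-\gamma)n\ge2m+2,\qquad n\le\frac{m^2}{(\Lambda b)^4}.
\end{equation}
Thus $\Lambda\le m=e^{o(L)}$. The number $J$ is admissible, but it exceeds every fixed power of~$m$. We also set
\begin{equation*}
\kappa=n-2m,\qquad D=1+\gamma n,\qquad M=m-5L,\qquad N=n-8L-1.
\end{equation*}
Then $D\le\kappa-1$, $\kappa\ge3$, $M\ge m/2$ and $2M\le N\le M^2$. Our goal in this section is Theorem~\ref{thm:block}.

\subsection{Riesz products}

We identify $Q=[0,1]^{N+1}$ with a torus, with coordinates $x=(x_0,\dots,x_N)$. We write $e(y)=e^{2\pi iy}$ and
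\begin{equation*}
|f|_{\pm M}^2=\sum_{k\in\Z^{N+1},\,k\ne0}|k|^{\pm2M}|\widehat f(k)|^2.
\end{equation*}
Fix a smooth function $\chi$, supported in the interior of $Q$, with $0\le\chi\le1$, $\int\chi\ge9/10$, and admissible derivatives up to order $m$. By the Leibniz rule there is an integer $j_0\ge0$, with $\Lambda^{j_0}$ admissible, such that
\begin{equation}\label{eqn:cutoff}
\|\nabla^M(\chi U)\|_{L^2(Q)}\le2\|\nabla^MU\|_{L^2(Q)}
\end{equation}
for every trigonometric polynomial $U$ whose frequencies all have length at least $\Lambda^{j_0}$. Since $m$ is large, $j_0<J$.

Let $a=2\lfloor\Lambda/(8b)\rfloor+1$, so that $\Lambda/(8b)\le a\le\Lambda$. Let $q$ be the positive multiple of
\begin{equation*}
\Bigl(\frac{\sin\pi ay}{a\sin\pi y}\Bigr)^b
\end{equation*}
with $\int_0^1q^2=1$. This is a trigonometric polynomial of degree at most $\Lambda/8$. The quotient in parentheses is at least $2/\pi$ if $|y|\le1/(2a)$, and is at most $1/4$ in absolute value if $\dist(y,\Z)\ge2/a$. Therefore
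\begin{equation}\label{eqn:q}
q(y)^2\le a(\pi/8)^{2b}\le\Lambda e^{-b}\quad\text{if }\dist(y,\Z)\ge16b/\Lambda.
\end{equation}

For $j_0\le j\le J$ let $q_j(y)=\prod_{j_0\le l<j}q(\Lambda^ly)$. Its degree is at most $\Lambda^j/7$. Since $q_j^2$ has degree less than $\Lambda^j$, induction shows that
\begin{equation}\label{eqn:Riesz}
\int_0^1q_j(y)^2\,\Phi(\Lambda^jy)\,dy=\int_0^1\Phi
\end{equation}
for every bounded function $\Phi$ of period $1$. For $j_0\le j<J$ and $1\le i\le N+1$, let
\begin{equation*}
\Pi_{j,i}(x)=\prod_{1\le l<i}q_{j+1}(x_l)\prod_{i\le l\le N}q_j(x_l),\qquad\Pi_*(x)=\prod_{l=1}^Nq_J(x_l).
\end{equation*}
These functions have norm $1$ in $L^2(Q)$. They form a chain from $\Pi_{j_0,1}=1$ to $\Pi_*$, in which $\Pi_{j,i+1}=\Pi_{j,i}\,q(\Lambda^jx_i)$ and $\Pi_{j,N+1}=\Pi_{j+1,1}$.

Let $\mathcal U$ be the family consisting of the functions
\begin{align*}
U_{j,i}&=\Pi_{j,i}\,e(\omega_jx_i),&\omega_j&=\lceil M^{1/2}N^{1/4}\rceil\Lambda^{j+1},\qquad j_0\le j<J,\quad1\le i\le N,\\
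U_*&=\Pi_*\,e(\omega_*x_0),&\omega_*&=MN\Lambda^J.
\end{align*}
It has at most $NJ+1$ members, and each of them satisfies \eqref{eqn:cutoff}. Finally, let
\begin{equation*}
E=\{x\in Q:\dist(\Lambda^jx_i,\Z)\le16b/\Lambda\text{ for all }j_0\le j<J\text{ and }1\le i\le N\}.
\end{equation*}
By \eqref{eqn:q} and \eqref{eqn:Riesz},
\begin{equation}\label{eqn:tail}
\int_{Q\setminus E}\Pi_*^2\le NJ\Lambda e^{-b}.
\end{equation}

The next lemma is the reason for the upper bound on $n$ in \eqref{eqn:hyp}.

\begin{lem}\label{lem:shift}
If $U=U_{j,i}$ and $k\ge1$ is an integer, then
\begin{equation*}
|U|_M\,|U\,e(k\Lambda^jx_i)|_{-M}\le2e^{-5L}.
\end{equation*}
\end{lem}

\begin{proof}
Write $\omega=\omega_j$ and $\eta=\Lambda^{j+1}$. Regard $|\widehat\Pi_{j,i}|^2$ as a probability distribution on frequencies $\xi\in\Z^{N+1}$. Because $\Pi_{j,i}$ is a product, the coordinates $\xi_l$ are independent. They satisfy $\xi_0=0$, $|\xi_i|\le\Lambda^j/7$, and $|\xi_l|\le\eta$ for all $l$. Let $S=\sum_{l\ne i}\xi_l^2$ and $Y=S-\EE S$. Since $N\le M^2$, we have $\EE S\le N\eta^2\le\omega^2$. By Hoeffding's lemma \cite{Hoe63}, for real $\mu$,
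\begin{equation}\label{eqn:Hoeffding}
\EE e^{\mu Y}\le\exp(\mu^2N\eta^4/8)\le\exp\bigl(\mu^2\omega^4/(8M^2)\bigr).
\end{equation}
Let
\begin{equation*}
\alpha=\EE S+(\omega+\Lambda^j/7)^2,\qquad\beta=\EE S+(\omega+6\Lambda^j/7)^2.
\end{equation*}
By \eqref{eqn:Hoeffding},
\begin{equation*}
|U|_M^2\le\EE(\alpha+Y)^M\le\alpha^M\EE e^{MY/\alpha}\le e^{1/8}\alpha^M.
\end{equation*}
We have $Y/\beta\ge-1/2$, and $(1+y)^{-M}\le1+e^{-2My}$ for $y\ge-1/2$. Hence
\begin{equation*}
|U\,e(k\Lambda^jx_i)|_{-M}^2\le\EE(\beta+Y)^{-M}\le(1+e^{1/2})\beta^{-M}.
\end{equation*}
The product of these two bounds is at most $4(\alpha/\beta)^M$. Now $\beta-\alpha\ge\frac{10}7\omega\Lambda^j$ and $\beta\le2.3\,\omega^2$. By \eqref{eqn:hyp},
\begin{equation*}
\frac{M\Lambda^j}\omega\ge\frac{M^{1/2}}{2N^{1/4}\Lambda}\ge\frac b3.
\end{equation*}
Thus $(\alpha/\beta)^M\le\exp(-0.6\,M\Lambda^j/\omega)\le e^{-10L}$.
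\end{proof}

\begin{lem}\label{lem:rigid}
Let $h\in L^2(Q)$ be real valued. Suppose that $\int_Qh\ge3/4$ and that $|hU|_M\le e^L|U|_M$ for every $U\in\mathcal U$. Then $\|hU_*\|_{L^2(E)}\ge1/4$.
\end{lem}

\begin{proof}
The polynomial $q^2-1$ has mean zero, degree at most $\Lambda/4$, and coefficients of modulus at most $1$. Since $h$ is real, the contributions of opposite frequencies below are complex conjugates. Thus, with $U=U_{j,i}$, Lemma~\ref{lem:shift} gives
\begin{equation*}
\biggl|\int_Qh\,(\Pi_{j,i+1}^2-\Pi_{j,i}^2)\biggr|\le2\sum_{1\le k\le\Lambda/4}\biggl|\int_QhU\,\overline{U\,e(k\Lambda^jx_i)}\biggr|\le\Lambda e^{-4L}.
\end{equation*}
There are at most $NJ$ steps in the chain, and $NJ\Lambda e^{-4L}\le1/4$. Therefore $\int_Qh\,\Pi_*^2\ge1/2$.

We have $|U_*|_M\le(\omega_*^2+N\Lambda^{2J})^{M/2}\le2\omega_*^M$. Neither $\1_E$ nor $\Pi_*$ depends on $x_0$, so every frequency of $\1_{Q\setminus E}U_*$ has length at least $\omega_*$. By \eqref{eqn:tail},
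\begin{equation*}
\biggl|\int_{Q\setminus E}h\,\Pi_*^2\biggr|\le|hU_*|_M\,|\1_{Q\setminus E}U_*|_{-M}\le2e^L(NJ\Lambda e^{-b})^{1/2}\le\frac14.
\end{equation*}
Hence $\int_Eh|U_*|^2\ge1/4$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Normal derivatives on a plane}

In the rest of this section we split $\R^n=\R^{N+1}\times\R^{8L}$ and write its points as $(x,z)$. Let $\mathcal A$ be the set of multiindices $\alpha\in\{0,1\}^{8L}$ with $|\alpha|=L$. It has at least $8^L$ elements. For $\alpha\in\mathcal A$, let $T_\alpha g=\partial_z^\alpha g(\,\cdot\,,0)$.

\begin{lem}\label{lem:trace}
There is a number $c_0$, with $c_0$ and $1/c_0$ admissible, such that
\begin{equation}\label{eqn:trace}
\sum_{\alpha\in\mathcal A}\|\nabla^MT_\alpha g\|_{L^2(\R^{N+1})}^2\le c_0\|g\|^2\quad\text{for all }g\in\dot W^{m,2}(\R^n).
\end{equation}
Given functions $V_\alpha\in C_0^\infty(\R^{N+1})$, there is a $g\in\dot W^{m,2}(\R^n)\cap C^{L+1}(\R^n)$, smooth where $z\ne0$, for which equality holds in \eqref{eqn:trace}, and such that the Taylor polynomial of degree $L$ of $g(x,\,\cdot\,)$ at $0$ is $\sum_\alpha V_\alpha(x)z^\alpha$.
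\end{lem}

\begin{proof}
We have $\widehat{T_\alpha g}(\xi)=\int(2\pi i\zeta)^\alpha\widehat g(\xi,\zeta)\,d\zeta$. By parity and scaling, if $\alpha$, $\alpha'\in\mathcal A$ then
\begin{equation*}
\int_{\R^{8L}}\frac{\zeta^\alpha\zeta^{\alpha'}}{(|\xi|^2+|\zeta|^2)^m}\,d\zeta=c_1\delta_{\alpha\alpha'}|\xi|^{-2M},
\end{equation*}
where $c_1$ does not depend on $\alpha$ and $c_1^{\pm1}$ are admissible. Thus \eqref{eqn:trace} is Bessel's inequality for each fixed $\xi$, integrated in $\xi$. Equality holds, and $T_\alpha g=V_\alpha$, if
\begin{equation*}
\widehat g(\xi,\zeta)=\frac{|\xi|^{2M}}{c_1(2\pi i)^L(|\xi|^2+|\zeta|^2)^m}\sum_\alpha\widehat V_\alpha(\xi)\,\zeta^\alpha.
\end{equation*}
For this $g$, the function $(1+|\xi|+|\zeta|)^{L+1}\widehat g$ is integrable, and $\Delta^mg$ is supported in $\{z=0\}$. The term of $g$ indexed by $\alpha$ is odd in each variable $z_l$ with $\alpha_l=1$, so its Taylor polynomial of degree $L$ is a multiple of $z^\alpha$.
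\end{proof}

We will also need an elementary fact about polynomials. A zero of a function is \emph{regular} if the gradient is nonzero there.

\begin{lem}\label{lem:divide}
Let $p\ne0$ be a real polynomial of degree at most one in each variable. If a polynomial $P$ is zero at every regular zero of $p$, then $p$ divides $P$.
\end{lem}

\begin{proof}
The irreducible factors of $p$ involve disjoint sets of variables, so it suffices to show that each of them divides $P$. Write one of them as $z_lp_1+p_2$, where $p_1\ne0$ and neither $p_1$ nor $p_2$ involves $z_l$. The points at which $p_1\ne0$, $z_l=-p_2/p_1$, and the other factors are nonzero, are regular zeros of $p$. Thus $-p_2/p_1$ is a root of $P$ over the field of rational functions of the remaining variables. The conclusion follows from Gauss's lemma.
\end{proof}

\subsection{The obstacle}

For $0<s\le\Lambda^{-J}$, let
\begin{equation*}
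\Sigma=E\times\{s<|z|<2s\},\qquad[f]^2=s^{-2m}\int_\Sigma|f|^2.
\end{equation*}
Fix some $\alpha_0\in\mathcal A$.

\begin{lem}\label{lem:obstacle}
There is an admissible $C_1\ge1$ such that, if $s=\Lambda^{-J}/C_1$, then there is a compact set $F\subset Q\times\{|z|\le s/2\}$ with $[\TT_Fz^{\alpha_0}]\ge1$.
\end{lem}

\begin{proof}
No constant in this proof depends on $s$, which is chosen at the end.

List the real and imaginary parts of the functions $U/\|\nabla^MU\|_{L^2(Q)}$, $U\in\mathcal U$, as $V_\alpha$, using distinct indices $\alpha\in\mathcal A\setminus\{\alpha_0\}$. This is possible because $2NJ+3\le8^L$. Let $V_\alpha=0$ for all other $\alpha$. Let $0<\lambda\le1$, and let $g_0$ be the extension of the functions $\lambda\chi V_\alpha$ given by Lemma~\ref{lem:trace}. By \eqref{eqn:cutoff},
\begin{equation}\label{eqn:g0}
c_0\|g_0\|^2\le4\lambda^2(NJ+1)\le\lambda^2e^{2L}.
\end{equation}
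Let $u=z^{\alpha_0}+g_0$. For each $x\in Q$, as $\delta\to0$, the functions $z\mapsto\delta^{-L}u(x,\delta z)$ converge in $C^1_{loc}$ to
\begin{equation*}
p_x(z)=z^{\alpha_0}+\lambda\chi(x)\sum_\alpha V_\alpha(x)z^\alpha.
\end{equation*}

\emph{Step 1: a sequence of obstacles.} The set
\begin{equation*}
Z=\{(x,z):x\in\operatorname{int}Q,\ 0<|z|<s/2,\ u(x,z)=0,\ \nabla_zu(x,z)\ne0\}
\end{equation*}
is a smooth hypersurface. It is a countable union of graphs, each expressing one of the variables $z_l$ as a smooth function of the other $n-1$ variables on a closed cube. Slice each cube by fixing its first $2m-2$ coordinates at rational values. We obtain countably many compact smooth pieces $\Gamma_1,\Gamma_2,\ldots\subset Z$ of codimension $2m-1$ in $\R^n$. Let $F_k=\Gamma_1\cup\dots\cup\Gamma_k$.

The set $F_k$ has $C_{m-1,2}$ capacity zero, and the continuous function $u$ is zero on it. By Theorem~\ref{thm:synthesis}, $u$ vanishes on $F_k$. Therefore $\TT_{F_k}z^{\alpha_0}=z^{\alpha_0}+g_k$ with $\|g_k\|\le\|g_0\|$. Along a subsequence, $g_k$ converges to some $g$, weakly in $\dot W^{m,2}(\R^n)$ and strongly in $L^2_{loc}(\R^n)$, and $\|g\|\le\|g_0\|$. Let $v=z^{\alpha_0}+g$. It suffices to prove that $[v]\ge2$.

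\emph{Step 2: the normal derivatives of $v$.} Since $m>(2m-1)/2$, functions in $W^{m,2}_{loc}$ have $L^2$ traces on all the slices of each graph, and these traces depend continuously on the slice. The trace of $v$ is zero on each $\Gamma_k$, and hence on $Z$.

For almost every $x$, the function $v(x,\,\cdot\,)$ lies in $W^{m,2}_{loc}(\R^{8L})\subset C^{L}(\R^{8L})$. Furthermore, there are smooth functions converging to $v$ in $W^{m,2}_{loc}(\R^n)$ that, for almost every $x$, also converge locally uniformly in $z$. Thus the trace on each graph is given almost everywhere by pointwise values. By Fubini's theorem and continuity in $z$, for almost every $x\in Q$ we have $v(x,z)=0$ for all $z$ with $(x,z)\in Z$.

Fix such an $x$. If $z_0$ is a regular zero of $p_x$, then there are points $z_\delta\to z_0$ with $(x,\delta z_\delta)\in Z$. Suppose that the Taylor polynomial of degree $L$ of $v(x,\,\cdot\,)$ is not zero, and let $P$ be its lowest nonzero homogeneous part. Dividing the equation $v(x,\delta z_\delta)=0$ by $\delta^{\deg P}$ and letting $\delta\to0$, we see that $P(z_0)=0$. By Lemma~\ref{lem:divide}, $p_x$ divides $P$. Since $\deg P\le L$, in all cases the Taylor polynomial is $h_0(x)p_x$ for some real number $h_0(x)$. That is, almost everywhere in $Q$,
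\begin{equation}\label{eqn:jets}
T_{\alpha_0}g=h_0-1,\qquad T_\alpha g=\lambda\chi h_0V_\alpha\quad\text{for }\alpha\ne\alpha_0.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eqn:trace} and \eqref{eqn:g0},
\begin{equation}\label{eqn:jets:bound}
\sum_\alpha\|\nabla^MT_\alpha g\|_{L^2(\R^{N+1})}^2\le\lambda^2e^{2L}.
\end{equation}
By Hardy's inequality in $\R^{N+1}$, $\|h_0-1\|_{L^2(Q)}\le C\lambda$. Fix $\lambda$, with $1/\lambda$ admissible, so that this is at most $1/10$. Then $h=\chi h_0$ satisfies $\int_Qh\ge3/4$. Since $h$ is zero near $\partial Q$, formulas \eqref{eqn:jets} and \eqref{eqn:jets:bound} show that $|hU|_M\le e^L|U|_M$ for all $U\in\mathcal U$. By Lemma~\ref{lem:rigid} and \eqref{eqn:jets},
\begin{equation*}
\int_E|\nabla_z^Lv(x,0)|^2\,dx\ge\frac{\lambda^2}{16\|\nabla^MU_*\|_{L^2(Q)}^2}\ge\frac{\Lambda^{-2JM}}C.
\end{equation*}
On the other hand, by the Sobolev and Poincar\'e inequalities in $\R^{8L}$ and scaling,
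\begin{equation*}
|\nabla_z^Lv(x,0)|^2\le Cs^{2M}\biggl(s^{-2m}\int_{s<|z|<2s}|v(x,z)|^2\,dz+\int_{|z|<2s}|\nabla_z^mv(x,z)|^2\,dz\biggr).
\end{equation*}
Since $\nabla_z^mv=\nabla_z^mg$, integration over $E$ gives $(s\Lambda^J)^{-2M}\le C([v]^2+\|g\|^2)$. As $\|g\|\le C$, we have $[v]\ge2$ if $C_1=(s\Lambda^J)^{-1}$ is a large enough admissible number.
\end{proof}

We fix this value of $s$ and let $\Sigma^*$ be the $s$-neighborhood of $\Sigma$. Both $F$ and $\Sigma^*$ lie in $B(0,n)$.

\begin{lem}\label{lem:Hardy}
We have $|\Sigma^*|\le Cs^{n-D}$, and $s^{-2m}\int_{\Sigma^*}|f|^2\le C\|f\|^2$ for all $f\in\dot W^{m,2}(\R^n)$.
\end{lem}

\begin{proof}
The definition of $E$ restricts each of the digits in places $j_0+1,\dots,J$ of the base $\Lambda$ expansions of $x_1,\dots,x_N$ to $32b\le\Lambda^\gamma$ values. Thus $E$ is a union of grid cubes of side $\Lambda^{-J}$, and if $0\le j\le J$, then a grid cube of side $\Lambda^{-j}$ contains at most $\Lambda^{j_0n}\Lambda^{D(J-j)}$ of them. It follows that
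\begin{equation*}
|\Sigma^*\cap B(y,t)|\le Cs^{n-D}t^D\quad\text{for all }y\in\R^n\text{ and }t\ge s.
\end{equation*}
This gives the first assertion. Summing over dyadic annuli and using $D\le\kappa-1$, we also obtain
\begin{equation*}
s^{-2m}G*\1_{\Sigma^*}\le C\sum_{k\ge0}2^{k(D-\kappa)}\le C.
\end{equation*}
By Schur's test, convolution with $G$ has norm at most $Cs^{2m}$ on $L^2(\Sigma^*)$. This operator is $RR^*$, where $R$ is the restriction map from $\dot W^{m,2}(\R^n)$ to $L^2(\Sigma^*)$. The second assertion follows.
\end{proof}

It remains to replace the polynomial $z^{\alpha_0}$ by a constant.

\begin{lem}\label{lem:constant}
There is a compact set $F'\subset B(0,C)$, with $\dist(F',\Sigma)\ge s/2$, such that $[w_{F'}]\ge1/C$.
\end{lem}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:obstacle}. Comparison with a cutoff of $-\psi$ shows that $\|\TT_F\psi-\psi\|\le C\|\psi\|_{C^m(B(0,2n))}$. By Lemma~\ref{lem:Hardy},
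\begin{equation}\label{eqn:T:bound}
[\TT_F\psi]\le C\|\psi\|_{C^m(B(0,2n))}.
\end{equation}
Because $w_F-1$ is the potential of a distribution supported in $F$, we have $|w_F(y)-1|\le C|y|^{-\kappa}$ for $|y|\ge3n$. Choose an admissible $R_1\ge4n$ such that $w_F\ge1/2$ outside $B(0,R_1-1)$.

Cutting off the harmonic polynomial $z^{\alpha_0}$, we may write $z^{\alpha_0}=G*f$ in $B(0,R_1)$, where $f$ is supported in $R_1\le|y|\le2R_1$ and $\|f\|_{L^1}\le C$. By Lemma~\ref{lem:obstacle} and Minkowski's inequality, there is a point $y$ in this annulus with
\begin{equation}\label{eqn:pole}
[\TT_FG(\,\cdot\,-y)]\ge1/C.
\end{equation}

Let $0<\delta<1/2$, let $F_\delta=F\cup\overline{B(y,\delta)}$, and let $\psi=w_F-w_{F_\delta}$. Let $\chi_\delta$ be a standard cutoff, supported in $B(y,2\delta)$ and equal to $1$ near $\overline{B(y,\delta)}$. Then $\psi$ is polyharmonic outside $F_\delta$, and $\psi-\chi_\delta w_F$ vanishes on $F_\delta$. Let $\nu$ be the part of $(-\Delta)^m\psi$ supported in $\overline{B(y,\delta)}$. It follows that
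\begin{equation*}
\psi=\TT_F(G*\nu),\qquad\langle\nu,w_F\rangle=\|\psi\|^2\le\|\chi_\delta w_F\|^2\le C\delta^\kappa.
\end{equation*}
Since $\psi\ge1/2$ in $B(y,\delta)$, Hardy's inequality gives $\|\psi\|^2\ge\delta^\kappa/C$. For smooth $\zeta$,
\begin{equation}\label{eqn:monopole}
|\langle\nu,\zeta-\zeta(y)\rangle|\le\|\psi\|\,\|\chi_\delta(\zeta-\zeta(y))\|\le C\delta^{\kappa+1}\|\zeta\|_{C^m(B(y,1))}.
\end{equation}
Taking $\zeta=w_F$, we find that $|\langle\nu,1\rangle|\ge\delta^\kappa(1/C-C\delta)$. Taking $\zeta$ to be a derivative of a translate of $G$, we find that
\begin{equation*}
\|G*\nu-\langle\nu,1\rangle G(\,\cdot\,-y)\|_{C^m(B(0,2n))}\le C\delta^{\kappa+1}.
\end{equation*}
By \eqref{eqn:T:bound} and \eqref{eqn:pole}, $[\psi]\ge\delta^\kappa(1/C-C\delta)$. For a suitable $\delta$ with $1/\delta$ admissible, we conclude that $[w_F-w_{F_\delta}]\ge1/C$. Thus one of $F$ and $F_\delta$ will serve as $F'$.
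\end{proof}

The following theorem is all that we will need from this section.

\begin{thm}\label{thm:block}
There are a compact set $F\subset B(0,1)$, a number $0<\rho\le e^{-J}$, and points $y_1,\dots,y_P\in\R^n$, where $P\le C\rho^{-D}$, with the following properties. First, $B(y_i,\rho)\subset B(0,1)$, and each $y_i$ is at distance at least $3\rho$ from $F$ and from the other points. Second,
\begin{align}
\label{eqn:block:upper}
\rho^\kappa\sum_{i=1}^P\fint_{B(y_i,\rho)}|f|^2&\le C\|f\|_{W^{m,2}(B(0,2))}^2\quad\text{for all }f\in W^{m,2}(B(0,2)),\\
\label{eqn:block:lower}
\rho^\kappa\sum_{i=1}^Pw_F(y_i)^2&\ge1/C.
\end{align}
\end{thm}

\begin{proof}
Let $F$ be the set $F'$ of Lemma~\ref{lem:constant} and let $\rho=s/10$. Let the points $y_i$ be the points of $\Sigma$ that lie in a translate of the lattice $3\rho\Z^n$. The average over all translates of $(3\rho)^n\sum_iw_F(y_i)^2$ is $\int_\Sigma w_F^2$, so some translate satisfies \eqref{eqn:block:lower}. The balls $B(y_i,\rho)$ are disjoint subsets of $\Sigma^*$. Thus Lemma~\ref{lem:Hardy} gives the bound on $P$, and bounds the left side of \eqref{eqn:block:upper} by $C\|f\|^2$. We now shrink the whole configuration by an admissible factor so that it lies in $B(0,1)$. Multiplying $f$ by a cutoff function gives \eqref{eqn:block:upper}.
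\end{proof}

\section{Counterexamples in Lipschitz domains}\label{sec:Lipschitz}

We keep the parameters of Section~\ref{sec:block}, and $x$ again denotes a point of $\R^n$. Functions on $\R^n$ will be regarded as $t$-independent functions on $\R^{n+1}$.

For each $R\ge1$, interior estimates and the Hahn--Banach theorem provide a linear functional $c=c_R$ on $L^2(\BB_R)$ such that
\begin{equation*}
|c(f)|\le C\|f\|_R,\qquad c(f)=f(0)\text{ if $f$ is polyharmonic in }\BB_{R/4}.
\end{equation*}
Until $R$ is fixed in Lemma~\ref{lem:growth}, no constant $C$ depends on $R$. Our first lemma says that an obstacle contained in a tube has little effect at large distances.

\begin{lem}\label{lem:tube}
Let $u\in L^2(\BB_R)$ be a solution in $\BB_R$ with an obstacle $\OO$ such that $\OO\cap\BB_R\subset\{|x|\le2\}$. If $1\le\sigma\le R$, then
\begin{equation*}
\|u\|_\sigma\le C\|u\|_R,\qquad\|u-c(u)\|_\sigma\le C\Bigl(\frac\sigma R+\frac1\sigma\Bigr)\|u\|_R.
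\end{equation*}
\end{lem}

\begin{proof}
It is enough to consider radii of the form $\sigma=2^{-k}R\ge1$. Let $\chi_\sigma$ be a standard cutoff, supported in $\BB_{\sigma/2}$ and equal to $1$ on $\BB_{\sigma/4}$. Let $\nu=(-\Delta)^mu$ and $e_\sigma=G*(\chi_\sigma\nu)$. By Lemma~\ref{lem:Caccioppoli}, the norm of $\chi_\sigma\nu$ as a functional on $\dot W^{m,2}(\R^{n+1})$ is at most $C\sigma^{(n+1)/2-m}\|u\|_\sigma$.

Let $\zeta\in C_0^\infty(B(0,4))$ equal $1$ on $B(0,3)$, and let $f\in C_0^\infty(\BB_\sigma)$. Since $n>2m+2$, Hardy's inequality in the variable $x$, followed by the dual of Hardy's inequality in $\R^{n+1}$, gives
\begin{equation*}
\|\zeta\,(G*f)\|\le C\|\nabla^{m+1}G*f\|_{L^2}\le C\sigma^{m-1}\|f\|_{L^2}.
\end{equation*}
Because $\langle e_\sigma,f\rangle=\langle\chi_\sigma\nu,\zeta\,(G*f)\rangle$, we obtain
\begin{equation}\label{eqn:e:sigma}
\|e_\sigma\|_\sigma\le C\sigma^{-1}\|u\|_\sigma.
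\end{equation}
The function $e_{2\sigma}-e_\sigma$ is polyharmonic in $\BB_{\sigma/4}$. By \eqref{eqn:e:sigma} and interior estimates, $\|e_{2\sigma}-e_\sigma\|_{\sigma'}\le C\sigma^{-1}\|u\|_{2\sigma}$ for all $\sigma'\le\sigma$. Summing over scales, we find that
\begin{equation}\label{eqn:e:R}
\|e_R\|_\sigma\le C\sigma^{-1}\max_{\sigma\le\sigma'\le R}\|u\|_{\sigma'}.
\end{equation}
The function $v=u-e_R$ is polyharmonic in $\BB_{R/4}$, and $\|v\|_R\le C\|u\|_R$. Thus
\begin{equation*}
|v(0)|\le C\|u\|_R,\qquad\|v-v(0)\|_\sigma\le C(\sigma/R)\|u\|_R.
\end{equation*}
Take the maximum of $\|u\|_\sigma\le\|v\|_\sigma+\|e_R\|_\sigma$ over those $\sigma$ for which the factor $C\sigma^{-1}$ in \eqref{eqn:e:R} is at most $1/2$. This proves the first assertion for such $\sigma$. The remaining radii are admissible, so it holds for them as well. The second assertion now follows from \eqref{eqn:e:R} and the bound $|c(u)-v(0)|=|c(e_R)|\le CR^{-1}\|u\|_R$.
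\end{proof}

Let $F$, $\rho$ and $y_i$ be as in Theorem~\ref{thm:block}, and let $w=w_F$. Let $R\ge256$ and $\tau=\rho/R$. Define
\begin{equation*}
S_i(x)=y_i+\tau x,\qquad S_i(x,t)=(y_i+\tau x,\tau t),
\end{equation*}
so that $S_i\BB_R=\BB((y_i,0),\rho)$. For a word $I=i_1\dots i_j$ of length $|I|=j\ge0$, let $S_I=S_{i_1}\circ\dots\circ S_{i_j}$. Let $\mathcal C\subset\R^n$ be the Cantor set generated by these maps, and let
\begin{equation*}
F_\infty=\mathcal C\cup\bigcup_IS_IF.
\end{equation*}
This is a compact subset of $B(0,1)$.

\begin{lem}\label{lem:cylinder}
If $u\in L^2(\BB_R)$ is a solution in $\BB_R$ with obstacle $F_\infty\times\R$, then
\begin{equation}\label{eqn:step}
\rho^\kappa\sum_{i=1}^P\|u\circ S_i-c(u)\,w\circ S_i\|_R^2\le\frac CR\|u\|_R^2.
\end{equation}
\end{lem}

\begin{proof}
Let $W=w_{F_\infty}$. Let $\zeta_i$ be a standard cutoff, supported in $B(y_i,3\tau)$ and equal to $1$ on $B(y_i,2\tau)$. Then $w(1-\sum_i\zeta_i)$ vanishes on $F_\infty$. By \eqref{eqn:Pythagoras}, interior estimates for $w$ in $B(y_i,\rho)$, and \eqref{eqn:block:upper},
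\begin{equation}\label{eqn:W:w}
\|W-w\|^2\le\sum_i\|\zeta_iw\|^2\le C\tau^\kappa\sum_i\fint_{B(y_i,\rho)}w^2\le CR^{-\kappa}.
\end{equation}

The function $f=u-c(u)W$ is a solution in $\BB_R$ with obstacle $F_\infty\times\R$. By Hardy's inequality, $\|W-1\|_\sigma\le C\sigma^{-\kappa/2}$. Lemma~\ref{lem:tube} with $\sigma=R^{1/2}$ therefore gives $\|f\|_\sigma\le CR^{-1/2}\|u\|_R$. Applying the same lemma to $f$ in $\BB_\sigma$, we obtain $\|f\|_{16}\le CR^{-1/2}\|u\|_R$.

Because the obstacle is a cylinder, difference quotients of $f$ in $t$ are also solutions. By Lemma~\ref{lem:Caccioppoli}, both $f$ and $\partial_tf$ have norm at most $C\|f\|_{16}$ in $W^{m,2}(\BB_3)$. Together with \eqref{eqn:W:w}, this yields
\begin{equation*}
\sup_{|t|\le1}\|u(\,\cdot\,,t)-c(u)w\|_{W^{m,2}(B(0,2))}\le CR^{-1/2}\|u\|_R.
\end{equation*}
We apply \eqref{eqn:block:upper} for each $t$ and average over $|t|<\rho$.
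\end{proof}

We now replace the cylinder by the region below a Lipschitz graph. For $T>1$, let
\begin{equation*}
\varphi_T(x)=\sup_I\bigl(T\tau^{|I|}-T^2\dist(x,S_IF)\bigr),\qquad\OO_T=\{(x,t):t\le\varphi_T(x)\}.
\end{equation*}
Then $\varphi_T\le T$, and $\varphi_T$ has Lipschitz constant at most $T^2$.

\begin{lem}\label{lem:graph}
If $T$ is large enough, then $\OO_T\cap\overline{\BB_{2R}}\subset\{|x|\le2\}$, and every solution $u\in L^2(\BB_R)$ in $\BB_R$ with obstacle $\OO_T$ satisfies \eqref{eqn:step}, with $C$ doubled. Moreover, each $u\circ S_i$ is again a solution in $\BB_R$ with obstacle $\OO_T$.
\end{lem}

\begin{proof}
If $(x,t)\in\OO_T\cap\overline{\BB_{2R}}$, then
\begin{equation}\label{eqn:near}
\dist(x,F_\infty)\le(T+2R)/T^2.
\end{equation}
This gives the first assertion. If $x\in B(y_i,\rho)$, then the words not beginning with $i$ contribute at most $T-T^2\rho<-\rho$ to the supremum defining $\varphi_T(x)$. The remaining words contribute $\tau\varphi_T(S_i^{-1}x)$. Thus $\OO_T\cap S_i\BB_R=S_i(\OO_T\cap\BB_R)$, which gives the last assertion.

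Suppose that \eqref{eqn:step}, with $C$ doubled, fails for solutions $u_T$ with $\|u_T\|_R=1$, along a sequence $T\to\infty$. By Lemma~\ref{lem:Caccioppoli}, a subsequence converges to some $u$, weakly in $L^2(\BB_R)$ and in $W^{m,2}_{loc}(\BB_R)$, and strongly in $L^2(\BB_2)$. By \eqref{eqn:near}, $u$ is polyharmonic outside $F_\infty\times\R$.

The function $u_T$ vanishes on $S_IF\times\R$ as soon as $T\tau^{|I|}\ge R$, and so $u$ vanishes on each of these sets. Since $P\tau^\kappa\le C\rho^{\kappa-D}<1$, the set $\mathcal C$ has dimension less than $\kappa$. Hence $\mathcal C\times\R$ has $C_{m,2}$ capacity zero. By Theorem~\ref{thm:synthesis}, $u$ vanishes on $F_\infty\times\R$. As $\|u\|_R\le1$ and $c(u_T)\to c(u)$, this contradicts Lemma~\ref{lem:cylinder}.
\end{proof}

\begin{lem}\label{lem:growth}
There is an admissible $R$ such that the following holds for $T$ as in Lemma~\ref{lem:graph}. If $u$ is a solution in $\BB_R$ with obstacle $\OO_T$, and $\|u\|_R\le4|c(u)|$, then
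\begin{equation}\label{eqn:growth}
\sum_{|I|=j}\|u\circ S_I\|_R^2\ge C^{-j-1}\tau^{-j\kappa}c(u)^2\quad\text{for all }j\ge0.
\end{equation}
\end{lem}

\begin{proof}
Let
\begin{equation*}
X_j^2=\rho^{j\kappa}\sum_{|I|=j}c(u\circ S_I)^2,\qquad Y_j^2=\rho^{j\kappa}\sum_{|I|=j}\|u\circ S_I\|_R^2.
\end{equation*}
The function $w\circ S_i$ is polyharmonic in $\BB_R$, so $c(w\circ S_i)=w(y_i)$. We apply \eqref{eqn:step} to each function $u\circ S_I$ and use Minkowski's inequality, together with \eqref{eqn:block:upper} and \eqref{eqn:block:lower}. We obtain a constant $C_2\ge1$, independent of $R$, with
\begin{equation*}
X_{j+1}\ge C_2^{-1}X_j-C_2R^{-1/2}Y_j,\qquad Y_{j+1}\le C_2X_j+C_2R^{-1/2}Y_j.
\end{equation*}
Let $R=256C_2^8$. If $Y_j\le4C_2^2X_j$, then $X_{j+1}\ge X_j/(2C_2)$ and $Y_{j+1}\le2C_2X_j\le4C_2^2X_{j+1}$. By induction, $X_j\ge(2C_2)^{-j}X_0$ for all $j$. Since $X_j\le CY_j$, and since $(\rho/\tau)^\kappa=R^\kappa$ is admissible, this proves \eqref{eqn:growth}.
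\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Choose $0<\gamma<1/2$ with $(1-\gamma)(1+\varepsilon)>1$, and let $A=5+4/\gamma$. If $m$ is large, then the hypotheses of the theorem imply \eqref{eqn:hyp}, and also
\begin{equation}\label{eqn:margin}
\frac{1+\varepsilon}n(n-D)\ge1+\frac1m.
\end{equation}
Fix $R$ and $T$ as in Lemma~\ref{lem:growth}, write $\varphi=\varphi_T$, and let
\begin{equation*}
\Omega=\{(x,t):|x|<3R,\ \varphi(x)<t<T+3R\}.
\end{equation*}
This is a bounded Lipschitz domain, and $\Omega\cap\BB_{2R}=\BB_{2R}\setminus\OO_T$.

We first choose $f$. Let $K=\OO_T\cap\overline{\BB_{2R}}$ and let $u_0=w_K$, defined in $\R^{n+1}$. Since $K$ lies in a tube of radius $2$ and length $4R$, we have $\|u_0-1\|^2\le CR$. By Hardy's inequality, $\|u_0-1\|_R^2\le CR^{-\kappa}$, with $C$ independent of $R$. Enlarging $C_2$ if necessary, we may assume that $\|u_0\|_R<2|c(u_0)|$.

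Let $\chi\in C_0^\infty(\BB_{2R})$ equal $1$ on $\BB_{3R/2}$. Then $\chi u_0\in W_0^{m,2}(\Omega)$, and it is polyharmonic in $\Omega\cap\BB_{3R/2}$. Thus in $\Omega$ we may write
\begin{equation*}
(-\Delta)^m(\chi u_0)=\sum_{|\alpha|\le m}\partial^\alpha h_\alpha,\qquad h_\alpha\in L^2(\Omega),\quad h_\alpha=0\text{ in }\Omega\cap\BB_R.
\end{equation*}
Approximate each $h_\alpha$ in $L^2$ by an element of $C_0^\infty(\Omega\setminus\overline{\BB_R})$. We obtain a function $f\in C_0^\infty(\Omega\setminus\overline{\BB_R})$ for which the solution $u\in W_0^{m,2}(\Omega)$ to $(-\Delta)^mu=f$ is so close to $\chi u_0$ that $\|u\|_R<4|c(u)|$. The extension of $u$ by zero is a solution in $\BB_R$ with obstacle $\OO_T$, and so satisfies \eqref{eqn:growth}.

Suppose that $\NT(\nabla^{m-1}u)\in L^p(\partial\Omega)$, where $p>2$. For the rest of the proof, $\lesssim$ allows constants that depend on everything except $j$. Let
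\begin{equation*}
H(x)=\sup\{|\nabla^{m-1}u(x,t)|:\varphi(x)<t<1\},
\end{equation*}
with $H(x)=0$ if $\varphi(x)\ge1$. By a change of aperture, $H\in L^p(B(0,1))$.

Let $j\ge1$ and $r=R\tau^j$. The balls $S_I\BB_R$, $|I|=j$, have radius $r$, and their projections $B_I$ to $\R^n$ are disjoint subsets of $B(0,1)$. Each $B_I$ contains $S_IF$, so $\varphi\ge-2T^2r$ on $B_I$. By Taylor's formula on vertical lines, $|u(x,t)|\lesssim r^{m-1}H(x)$ almost everywhere in $S_I\BB_R$. By H\"older's inequality,
\begin{equation*}
\sum_{|I|=j}\|u\circ S_I\|_R^2\lesssim r^{2m-2-n}\int_{\bigcup B_I}H^2\lesssim\tau^{-j(\kappa+2)}(P\tau^n)^{j(1-2/p)}.
\end{equation*}
We compare this with \eqref{eqn:growth}, take $j$th roots, and let $j\to\infty$. Since $P\le C\tau^{-D}$, we obtain
\begin{equation*}
1\le C\tau^{(n-D)(1-2/p)-2}
\end{equation*}
with $C$ admissible. If $1/2-1/p\ge(1+\varepsilon)/n$, then by \eqref{eqn:margin} the right side is at most $Ce^{-2J/m}$. This is less than $1$ for large $m$, because $J\ge m^{\log\log m}$. We have reached a contradiction.
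\end{proof}

\begin{rmk}
The same function satisfies $\nabla^mu\notin L^q(\Omega)$ if $1-2/q\ge(1+\varepsilon)/n$. Indeed, $u$ is zero on a fixed fraction of each ball $S_I\BB_R$. If $\nabla^mu\in L^q(\Omega)$, then the Poincar\'e and H\"older inequalities bound the sum in \eqref{eqn:growth} by a multiple of $\tau^{-j(\kappa+1)}(P\tau^{n+1})^{j(1-2/q)}$, and we reach a contradiction as before. Thus the range $|1-2/q|\le1/(n+1)$ for $W^{m,q}$ estimates given in \cite{Gen25} is also asymptotically optimal for $\Delta^m$ in these dimensions.
\end{rmk}

\begin{proof}[Proof of the bound~\eqref{eqn:main:upper}]
Let $A$ be as in Theorem~\ref{thm:example}, and let $n_0=\lceil m^2/(\log m)^A\rceil$. If $n\le2m(1+\varepsilon)$, then the bound follows from \eqref{eqn:known}. If $2m(1+\varepsilon)\le n\le n_0$, let $\Omega$, $f$ and $u$ be as in Theorem~\ref{thm:example}. Then $u-G*f$ is the variational solution with the smooth data $-G*f$. By Theorem~\ref{thm:Shen}, $(D)_p$ is not well posed if $1/2-1/p\ge(1+\varepsilon)/n$.

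Finally, let $n>n_0$. Let $\Omega_0\subset\R^{n_0+1}$, $f$ and $u$ be given by Theorem~\ref{thm:example}, and let $1/2-1/p=(1+\varepsilon)/n_0$. We show that $(D)_p$ is not well posed in the Lipschitz domain $\Omega=\Omega_0\times(-1,1)^{n-n_0}$.

The function $\NT(\nabla^{m-1}u)$ is in $L^2(\partial\Omega_0)$ but not in $L^p(\partial\Omega_0)$. We may therefore choose $q\in(2,p]$ such that it is in $L^{qn_0/(n_0+1)}(\partial\Omega_0)$ but not in $L^q(\partial\Omega_0)$. By the standard inequality
\begin{equation*}
\|H\|_{L^q(\Omega_0)}\le C(\Omega_0,q)\|\NT H\|_{L^{qn_0/(n_0+1)}(\partial\Omega_0)},
\end{equation*}
the extension of $u$ by zero lies in $W^{m-1,q}$ as well as in $W^{m,2}$. By a partition of unity, translation and mollification, there are $u_k\in C_0^\infty(\Omega_0)$ converging to $u$ in both spaces.

Regard $u_k-G*f$ and $u-G*f$ as functions on $\Omega$ that do not depend on the new variables. The boundary data of $u_k-G*f$ are bounded in $L^q(\partial\Omega)$. The corresponding variational solutions converge in $W^{m,2}(\Omega)$ to the polyharmonic function $u-G*f$. If $(D)_q$ were well posed in $\Omega$, Fatou's lemma would give $\NT(\nabla^{m-1}u)\in L^q(\partial\Omega)$, and hence $\NT(\nabla^{m-1}u)\in L^q(\partial\Omega_0)$. This is false. Thus $(D)_q$, and with it $(D)_p$, is not well posed in $\Omega$.
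\end{proof}

\section{Estimates that are uniform in the dimension}\label{sec:positive}

In this section $m\ge2$ is arbitrary, $n\ge2^{14}m^2$, and $\theta=2^{-11}/m$. The conventions of Section~\ref{sec:constants} no longer apply, and $C$ may depend on $m$ and $n$ in any way.

Let $f\in C_0^\infty(\BB_2)$ be nonnegative, with $\int f=1$. Let
\begin{equation*}
\ell=\log(|X|^{1-n}*f),\qquad\varrho=-\Delta\ell.
\end{equation*}
Since $e^\ell$ is superharmonic, $\varrho\ge|\nabla\ell|^2$. Also, $(1+|X|)^2\varrho$ is bounded. Let $P_s=e^{s\Delta}$ be the heat semigroup on $\R^{n+1}$, and for $s>0$ define
\begin{equation*}
\Phi_s=2\int_1^\infty P_{s\sigma}\ell\,\frac{d\sigma}{\sigma^3},\qquad
\delta_s=-s\,\partial_s\Phi_s=2s\int_1^\infty P_{s\sigma}\varrho\,\frac{d\sigma}{\sigma^2}=2s^2\int_s^\infty P_\sigma\varrho\,\frac{d\sigma}{\sigma^2}.
\end{equation*}
Then $\delta_s$ is positive and bounded uniformly in $s$, and the last formula shows that
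\begin{equation}\label{eqn:slow}
s\,\partial_s\delta_s\le2\delta_s.
\end{equation}
By superharmonicity of $\ell$ and by Jensen's inequality,
\begin{equation}\label{eqn:Phi:upper}
e^{\Phi_s}\le\min(e^\ell,Cs^{-(n-1)/2}).
\end{equation}
Because $\theta(n-1)/2>2m$, the functions
\begin{equation*}
w_j=\int_0^\infty s^{2m-j}e^{\theta\Phi_s}\frac{ds}s,\qquad0\le j\le m,
\end{equation*}
are bounded. Our weight is $w=w_0$. The constants in the next two lemmas do not depend on the dimension.

\begin{lem}\label{lem:w:derivatives}
If $1\le j\le m$, then $|\nabla^jw|\le2^jj!\,(w\,w_j)^{1/2}$.
\end{lem}

\begin{proof}
Bessel's inequality for the Hermite expansion of a bounded function $g$ gives $|\nabla^kP_\sigma g|^2\le k!\,(2\sigma)^{-k}P_\sigma|g|^2$. We apply this to the components of $\nabla\ell$. Since $2\sigma^{-3}d\sigma$ is a probability measure on $(1,\infty)$, we obtain
\begin{equation}\label{eqn:Phi:derivatives}
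|\nabla^k\Phi_s|^2\le(k-1)!\,s^{-k}\delta_s\quad\text{for }k\ge1.
\end{equation}
In particular $|\nabla^k\Phi_s|\le k!\,s^{-k/2}\delta_s^{1/2}$. By Fa\`a di Bruno's formula,
\begin{align*}
|\nabla^je^{\theta\Phi_s}|
&\le s^{-j/2}e^{\theta\Phi_s}\sum_{i=1}^j\frac{j!}{i!}\binom{j-1}{i-1}(\theta\delta_s^{1/2})^i
\le j!\,s^{-j/2}(1+\theta\delta_s^{1/2})^je^{\theta\Phi_s}.
\end{align*}
If $m\le\beta\le2m$ and $1\le i\le m$, then integration by parts in $s$ gives
\begin{equation}\label{eqn:parts}
\theta\int_0^\infty s^\beta\delta_s^ie^{\theta\Phi_s}\frac{ds}s=\int_0^\infty\Bigl(\beta+(i-1)\frac{s\,\partial_s\delta_s}{\delta_s}\Bigr)s^\beta\delta_s^{i-1}e^{\theta\Phi_s}\frac{ds}s.
\end{equation}
There are no boundary terms, by \eqref{eqn:Phi:upper}. By \eqref{eqn:slow}, the factor in parentheses is at most $4m$. Therefore
\begin{equation*}
\int_0^\infty s^{2m-j}(\theta^2\delta_s)^je^{\theta\Phi_s}\frac{ds}s\le(4m\theta)^jw_j\le w_j.
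\end{equation*}
The lemma follows from the Cauchy--Schwarz inequality in $s$ and the inequality $(1+y)^{2j}\le2^{2j-1}(1+y^{2j})$.
\end{proof}

\begin{lem}\label{lem:w:Hardy}
If $0\le j<m$ and $g\in C_0^\infty(\R^{n+1})$, then
\begin{equation*}
\int w_{j+1}\,g^2\le\frac{32\theta}m\int w_j|\nabla g|^2.
\end{equation*}
\end{lem}

\begin{proof}
Let $\vec b_s=2\int_1^\infty P_{s\sigma}\nabla\ell\,\sigma^{-2}d\sigma$. Then $-\operatorname{div}\vec b_s=\delta_s/s$ and $|\vec b_s|^2\le2\delta_s/s$. Let $I=\int(\delta_s/s)e^{\theta\Phi_s}g^2\,dX$. Integrating by parts and using \eqref{eqn:Phi:derivatives} with $k=1$, we have
\begin{equation*}
I=\int e^{\theta\Phi_s}\,\vec b_s\cdot(\theta g^2\nabla\Phi_s+2g\nabla g)\le\sqrt2\,\theta I+2\sqrt{2I}\biggl(\int e^{\theta\Phi_s}|\nabla g|^2\biggr)^{1/2}.
\end{equation*}
Hence $I\le32\int e^{\theta\Phi_s}|\nabla g|^2$. We multiply by $\theta s^{2m-j}$ and integrate with respect to $ds/s$. By \eqref{eqn:parts} with $i=1$, the left side becomes $(2m-j-1)\int w_{j+1}g^2$, and $2m-j-1\ge m$.
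\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $v\in C_0^\infty(\R^{n+1})$. By the Leibniz rule and Lemma~\ref{lem:w:derivatives},
\begin{equation*}
|\nabla^m(wv)-w\nabla^mv|\le\sum_{j=1}^m(2m)^j(w\,w_j)^{1/2}|\nabla^{m-j}v|.
\end{equation*}
By Lemma~\ref{lem:w:Hardy}, $\int w_j|\nabla^{m-j}v|^2\le(32\theta/m)^j\int w|\nabla^mv|^2$. Since $2m(32\theta/m)^{1/2}=1/4$, we conclude that
\begin{equation}\label{eqn:positive}
\int\nabla^m(wv)\cdot\nabla^mv\ge\frac23\int w|\nabla^mv|^2.
\end{equation}
By density, this holds for all $v\in W^{m,2}(\R^{n+1})$.

Let $v=\chi u$, where $\chi\in C_0^\infty(\BB_4)$ equals $1$ on $\BB_3$. Let $\chi'\in C_0^\infty(\BB_3)$ equal $1$ on $\BB_{5/2}$. We may test the equation for $u$ with $\chi'wu$. Thus the left side of \eqref{eqn:positive} equals $\int\nabla^m((1-\chi')wv)\cdot\nabla^mv$. Outside $\BB_{5/2}$ we have $e^\ell\le2^{n-1}$. By \eqref{eqn:Phi:upper} and Lemma~\ref{lem:w:derivatives}, $w$ and its derivatives up to order $m$ are bounded there by a constant independent of~$f$. Therefore
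\begin{equation}\label{eqn:weighted}
\int_{\BB_3}w|\nabla^mu|^2\le C\|u\|_{W^{m,2}(\BB_4)}^2.
\end{equation}

We next bound $w$ from below. For all $X$ and $Y$,
\begin{equation*}
e^{\ell(Y)}\ge(|X-Y|+r)^{1-n}\int_{\BB(X,r)}f.
\end{equation*}
Taking logarithms and averaging, we see that $e^{\Phi_s(X)}\ge C^{-1}r^2\fint_{\BB(X,r)}f$ for $0<s\le r^2$. By Jensen's inequality,
\begin{equation*}
w(X)\ge C^{-1}r^{4m+2\theta}\fint_{\BB(X,r)}f^\theta.
\end{equation*}
Let $E_r(X)=\fint_{\BB(X,r)}|\nabla^mu|^2$. By \eqref{eqn:weighted} and Fubini's theorem,
\begin{equation*}
\int_{\BB_2}f^\theta E_r\le Cr^{-4m-1}\|u\|_{W^{m,2}(\BB_4)}^2.
\end{equation*}
The supremum of the left side over all $f$ is the norm of $E_r$ in $L^{1/(1-\theta)}(\BB_2)$.
\end{proof}

\begin{proof}[Proof of the bound~\eqref{eqn:main:lower}]
By \eqref{eqn:known}, we need only consider $n\ge2^{14}m^2$. Define $p>2$ by
\begin{equation*}
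1-\frac2p=\frac\theta{4m+1},\qquad\text{so that}\qquad\frac12-\frac1p\ge\frac{2^{-15}}{m^2}.
\end{equation*}
We will verify \eqref{eqn:RH}. From now on, constants may also depend on the Lipschitz character of $\Omega$.

We first prove a local estimate, rescaled from a small ball centered on the boundary. Suppose that $0\in\partial\Omega$, that $\partial\Omega\cap\BB_8$ is a Lipschitz graph, and that $u$ is a solution in $\BB_8$ with obstacle $\R^{n+1}\setminus\Omega$, normalized so that $\|\nabla^{m-1}u\|_8=1$. By the Caccioppoli and Poincar\'e inequalities, $\|u\|_{W^{m,2}(\BB_4)}\le C$. In particular, $\|E_r\|_{L^1(\BB_2)}\le C$ for $0<r\le1$. Interpolating between this bound and Theorem~\ref{thm:energy}, we obtain
\begin{equation}\label{eqn:interpolated}
\|E_r\|_{L^{p/2}(\BB_2)}\le Cr^{-1}.
\end{equation}

Let $0<r\le1/4$ and $Q\in\partial\Omega\cap\BB_1$. Let $\NT_r(Q)$ be the supremum of $|\nabla^{m-1}u(X)|$ over the points $X$ of the nontangential region at $Q$ with $r/2<|X-Q|\le r$. The function $u$ is zero on a fixed fraction of $\BB(Q,2r)$. By interior estimates and the Poincar\'e inequality,
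\begin{equation*}
\NT_r(Q)^2\le Cr^2\fint_{\BB(Q,2r)}|\nabla^mu|^2\le Cr^2E_{3r}(Y)\quad\text{for all }Y\in\BB(Q,r).
\end{equation*}
We raise this to the power $p/2$, average in $Y$ and integrate in $Q$. By \eqref{eqn:interpolated},
\begin{equation*}
\int_{\partial\Omega\cap\BB_1}\NT_r^p\le Cr^{p-1}\int_{\BB_2}E_{3r}^{p/2}\le Cr^{p/2-1}.
\end{equation*}
Since $p>2$, we may sum over $r=2^{-k}$, $k\ge2$. Thus the nontangential maximal function of $\nabla^{m-1}u$, truncated at distance $1/4$, has norm at most $C$ in $L^p(\partial\Omega\cap\BB_1)$.

Now let $v$, $Q$ and $r$ be as in Theorem~\ref{thm:Shen}(b). By Remark~\ref{rmk:local}, the local estimate applies in balls of radius $cr$, for a small constant $c$, centered on $\partial\Omega\cap\BB(Q,r)$. In each such ball, the $L^2$ average of $\nabla^{m-1}v$ is bounded by the right side of \eqref{eqn:RH}. A covering argument therefore controls the part of $\NT(\nabla^{m-1}v)$ coming from points near the boundary. By interior estimates, the remaining part is bounded pointwise by the right side of \eqref{eqn:RH}; see \cite[formula~(4.7)]{She06B}. Hence \eqref{eqn:RH} holds and $(D)_p$ is well posed. This completes the proof of Theorem~\ref{thm:main}.
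\end{proof}

\end{document}
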